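\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{examples}[theorem]{Examples}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{chunk}[theorem]{}
\numberwithin{equation}{theorem}

\newcommand{\up}[1]{{{}^{#1}\!}}
\newcommand{\ov}{\overline}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\edim}{\operatorname{edim}}
\newcommand{\curv}{\operatorname{curv}}
\newcommand{\fpt}{\operatorname{fpt}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\mult}{\operatorname{e}}
\newcommand{\ehk}{\operatorname{e}_{\mathrm{HK}}}
\newcommand{\nvol}{\widehat{\operatorname{vol}}}
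\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\BC}{{\mathbb C}}
\newcommand{\BF}{{\mathbb F}}
\newcommand{\BQ}{{\mathbb Q}}
\newcommand{\BZ}{{\mathbb Z}}

\begin{document}

\title[Frobenius and boundedness of singularities]{Free summands of Frobenius pushforwards\\ and boundedness of singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A strongly $F$-regular local ring of dimension $d$ and $F$-signature $s$ is shown to have multiplicity at most $d!\,s^{1-d}$; the exponent is optimal. Polarized varieties of fixed dimension whose section rings have $F$-signature bounded below are shown to form a bounded family, over all positive characteristics at once. By reduction modulo primes, a complex klt singularity of normalized volume $\theta d^d$ has multiplicity at most $(d!)^d\theta^{1-d}$. In both settings one obtains explicit linear containments of symbolic powers in ordinary powers. The results come from an estimate involving a single Frobenius pushforward of a single module.
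\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a commutative Noetherian local ring of characteristic $p>0$ and dimension $d\ge1$, whose Frobenius endomorphism $\phi$ is finite. For an $R$-module $M$, let $\up{\phi^i}M$ denote the module obtained by restricting scalars along $\phi^i$. Kunz \cite{Ku} proved that $R$ is regular if and only if $\up{\phi}R$ is free. Avramov, Hochster, Iyengar, and Yao \cite{AHIY} showed that regularity already follows when $\up{\phi^i}M$ is free, or just has finite flat dimension, for one $i\ge1$ and one finite module $M\ne0$. This paper is about what can be said when only a part of $\up{\phi^i}M$ is free.

For a finite module $N$ of positive rank over a local domain, let $\sigma(N)$ be the largest rank of a free direct summand of $N$, divided by the rank of $N$. The numbers $\sigma(\up{\phi^i}R)$ converge to the \emph{$F$-signature} $s(R)$, which is positive precisely when $R$ is strongly $F$-regular. Writing $\mult(R)$ for the multiplicity and $\edim R$ for the embedding dimension, we prove:

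\begin{theorem}
\label{ithm:p}
If $s=s(R)$ is positive, then
\[
\mult(R)\le d!\,s^{1-d}\qquad\text{and}\qquad \edim R\le d!\,s^{1-d}+d-1\,.
\]
\end{theorem}

Veronese subrings show that the exponent cannot be improved. To our knowledge, for $d\ge3$ no bound depending only on $d$ and $s$ was known; earlier results are discussed in Remark \ref{rem:earlier}.

Theorem \ref{ithm:p} is a boundedness statement. Once $d$ and a positive lower bound for $s(R)$ are fixed, only finitely many Hilbert functions occur, whatever the characteristic. For graded rings more is true. Section \ref{S:graded} shows that polarized varieties, and $\BQ$-Fano varieties, of fixed dimension and with $F$-signature bounded below are fibers of a single family of finite type over $\BZ$.

In characteristic zero the place of the $F$-signature is taken by the normalized volume $\nvol$ of a klt singularity, whose definition is recalled in \ref{ch:volume}. Xu and Zhuang \cite{XZ} proved that a positive lower bound for it bounds the embedding dimension. Their argument rests on the minimal model program and on Birkar's boundedness theorems, and it gives no explicit constant. Frobenius yields one, with the optimal exponent:

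\begin{theorem}
\label{ithm:zero}
Let $(X,\Delta)$ be a complex klt pair of dimension $d\ge1$, let $x$ be a closed point of $X$, and set $R=\mathcal O_{X,x}$ and $\theta=\nvol(x,X,\Delta)/d^d$. One then has
\[
\mult(R)\le (d!)^d\,\theta^{1-d}\qquad\text{and}\qquad \edim R\le (d!)^d\,\theta^{1-d}+d-1\,.
\]
If $I$ is a non-zero proper radical ideal of $R$ whose minimal primes have height at most $h$, then $I^{(m)}\subseteq I^n$ holds whenever $m\theta>d!\,h(n+d-1)$.
\end{theorem}

The last assertion extends to klt singularities, with a larger constant, the uniform containments that Ein, Lazarsfeld, and Smith \cite{ELS} found for smooth varieties. Its counterpart in characteristic $p$ is Corollary \ref{cor:symbolic}.

Theorem \ref{ithm:p} is a limit case of Theorem \ref{thm:main}, which, like the result of \cite{AHIY}, involves one module and one power of $\phi$. The mechanism is simple. Multiplication by $f\in R$ on $M$ is an endomorphism of $\up{\phi^i}M$ whose $p^i$th power is the scalar $f$. If the image of this endomorphism projects to zero in a large free summand modulo the maximal ideal, then its determinant vanishes to high order, and hence so does $f$. This is special to Frobenius, and no claim is made about the other contracting endomorphisms treated in \cite{AHIY}. Nor do we claim that the factorials are best possible.

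Section \ref{S:invariants} collects known facts, and Section \ref{S:det} contains the determinant estimate. The main theorem is proved in Section \ref{S:main}. Section \ref{S:zero}, which does not depend on Section \ref{S:graded}, uses differential operators to carry the results to characteristic zero.

\section{Numerical invariants}
\label{S:invariants}

In what follows $(R,\fm,k)$ is a commutative Noetherian local ring of dimension $d\ge1$. Length is denoted by $\ell$, the multiplicity of an $\fm$-primary ideal $I$ by $\mult(I)$, and the integral closure of an ideal $I$ by $\ov I$.

\begin{chunk}
\label{ch:closure}
When $R$ is a domain, a \emph{valuation of $R$} means a discrete valuation $v$ of its field of fractions that is non-negative on $R$. An element $f$ lies in $\ov I$ if and only if $v(f)\ge v(I)$ holds for every such $v$; see \cite[\S6.8]{HS}. In particular, $v(\fm)>0$ for some $v$.

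If $I\subseteq\ov J$, then there is an integer $c$ with $I^{n+c}\subseteq J^n$ for all $n$. When $k$ is infinite, each proper ideal has a reduction generated by $d$ elements. One can make $k$ infinite by passing to the faithfully flat extension $R(t)=R[t]_{\fm R[t]}$, which preserves dimension, lengths, and multiplicities.
\end{chunk}

For the rest of this section, and in Sections \ref{S:det} and \ref{S:main}, the ring $R$ has characteristic $p>0$ and its Frobenius endomorphism $\phi$ is finite. The letter $q$ stands for $p^i$.

\begin{chunk}
\label{ch:splitting}
The $i$th \emph{splitting ideal} of $R$ is
\[
I_i=\{f\in R\mid \psi(f)\in\fm\text{ for all }\psi\in\Hom_R(\up{\phi^i}R,R)\}\,.
\]
Thus $I_0=\fm$. It follows from the definition that
\begin{equation}
\label{eq:splitting}
I_i^{[p^j]}\subseteq I_{i+j}\qquad\text{and}\qquad \psi(I_{i+j})\subseteq I_j\quad\text{for all }\psi\in\Hom_R(\up{\phi^i}R,R)\,.
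\end{equation}
In particular, $I_i$ contains $\fm^{[q]}$. The $F$-signature, introduced in \cite{HL}, is the limit of $\ell(R/I_i)/q^d$. When $R$ is a domain, Tucker \cite[\S\S3--4]{Tu} proves
\begin{align}
\label{eq:sigma}
\ell(R/I_i)&=q^d\,\sigma(\up{\phi^i}R)\,,\\
\label{eq:tucker}
s(R)&=\lim_i\frac{\ell(R/I_i)}{q^d}=\lim_i\frac{\ehk(I_i)}{q^d}\,,
\end{align}
where $\ehk(I)=\lim_j\ell(R/I^{[p^j]})/p^{jd}$. The inclusions $I^{[p^j]}\subseteq I^{p^j}$ give
\begin{equation}
\label{eq:hk}
\mult(I)\le d!\,\ehk(I)\,.
\end{equation}
\end{chunk}

\begin{chunk}
\label{ch:regular}
A domain $R$ is \emph{strongly $F$-regular} if $\bigcap_iI_i=0$. By \cite{AL}, one has $s(R)>0$ if and only if $R$ is a strongly $F$-regular domain. Such a ring is normal and Cohen--Macaulay, its ideals are tightly closed, and $R(t)$ is again strongly $F$-regular; see \cite{HH1}.

Assume that $R$ is strongly $F$-regular. If $J$ is a reduction of $I$ generated by $d$ elements, then $\ov{I^{n+d-1}}\subseteq J^n$ for $n\ge1$, by the Brian\c{c}on--Skoda theorem \cite[5.4]{HH2}. After passing to $R(t)$, this yields
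\begin{align}
\label{eq:bs}
\ov{I^{n+d-1}}&\subseteq I^n\qquad\text{for every ideal }I\,,\\
\label{eq:colength}
\ell(R/\ov{\fm^n})&\ge\mult(R)\binom nd\,.
\end{align}
Indeed, a minimal reduction $J$ of $\fm$ is generated by a regular sequence and has colength $\mult(R)$, so $\ell(R/J^{n-d+1})=\mult(R)\binom nd$ for $n\ge d$. For $n<d$ the binomial coefficient is zero.
\end{chunk}

\begin{chunk}
\label{ch:fpt}
When $R$ is strongly $F$-regular, the \emph{$F$-pure threshold} \cite{TW} of a non-zero proper ideal $\fb$ is the number
\[
\fpt(\fb)=\lim_i\frac{\max\{m\mid \fb^m\not\subseteq I_i\}}{q}\,.
\]
In view of \ref{ch:closure}, for non-zero proper ideals $\fb$ and $\fc$ one has
\begin{equation}
\label{eq:fpt}
\fb^m\subseteq\ov{\fc^n}\implies n\fpt(\fb)\le m\fpt(\fc)\,.
\end{equation}
\end{chunk}

\section{Determinants}
\label{S:det}

In this section $R$ is a domain with field of fractions $K$. The determinant of an endomorphism $\alpha$ of a finite $R$-module means that of $\alpha\otimes_RK$. The lemma does not use the characteristic.

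\begin{lemma}
\label{lem:det}
Let $N$ be a finite $R$-module, $\pi\colon N\to R^a$ a surjective homomorphism, and $I$ an ideal. If an endomorphism $\alpha$ of $N$ satisfies $\pi\alpha(N)\subseteq IR^a$, then
\[
v(\det\alpha)\ge a\,v(I)\qquad\text{for every valuation $v$ of $R$.}
\]
\end{lemma}

\begin{proof}
Let $V$ be the valuation ring of $v$, and let $L$ be the $V$-submodule of $N\otimes_RK$ generated by the image of $N$. It is finite and torsion-free, hence free, and it spans $N\otimes_RK$. Extending $\alpha$ and $\pi$ to $K$-linear maps, one has
\[
\alpha(L)\subseteq L\,,\qquad \pi(L)=V^a\,,\qquad \pi\alpha(L)\subseteq IV^a\,.
\]
Choose a basis of $L$ in which $\pi$ is the projection onto the first $a$ coordinates. The matrix of $\alpha$ in this basis has entries in $V$, and those in its first $a$ rows lie in $IV$. Thus $\det\alpha$ is in $I^aV$.
\end{proof}

\begin{proposition}
\label{prop:key}
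Let $I$ be an ideal and $f$ an element of $R$, such that $\psi(f)\in I$ for all $\psi\in\Hom_R(\up{\phi^i}R,R)$.

For every finite $R$-module $M$ of positive rank and every valuation $v$ of $R$ one has
\[
v(f)\ge q\,\sigma(\up{\phi^i}M)\,v(I)\,.
\]
\end{proposition}

\begin{proof}
Set $N=\up{\phi^i}M$ and let $r$ be its rank. Choose a surjection $\pi\colon N\to R^a$ with $a=r\sigma(N)$, and let $\pi_1,\dots,\pi_a$ be its components. Define $\alpha\colon N\to N$ by $\alpha(u)=fu$, using the \emph{original} action of $R$ on $M$. This map is $R$-linear.

For $u\in M$, the rule $b\mapsto\pi_j(bu)$ defines an element of $\Hom_R(\up{\phi^i}R,R)$, so $\pi_j(fu)$ lies in $I$. Lemma \ref{lem:det} now gives $v(\det\alpha)\ge a\,v(I)$.

On the other hand, $\alpha^q(u)=f^qu$, which is to say that $\alpha^q$ is the action of the scalar $f$ on $N$. Hence $(\det\alpha)^q=f^r$, and we get
\[
r\,v(f)=q\,v(\det\alpha)\ge q\,a\,v(I)\,.\qedhere
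\]
\end{proof}

\section{The Frobenius endomorphism}
\label{S:main}

Here is the result from which the bounds on multiplicity are deduced.

\begin{theorem}
\label{thm:main}
Let $R$ be a domain and $M$ a finite $R$-module of positive rank. Fix $i\ge1$, and set $q=p^i$, $\sigma=\sigma(\up{\phi^i}M)$, and $n=\lfloor\sigma q\rfloor$.

If $\sigma>1/q$, then $R$ is strongly $F$-regular, and one has
\[
I_i\subseteq\ov{\fm^n}\qquad\text{and}\qquad \mult(R)\binom nd\le q^d\,\sigma(\up{\phi^i}R)\le q^d\,.
\]
\end{theorem}

We first compare this with what was known.

\begin{remark}
\label{rem:earlier}
When $\sigma=1$ and $M$ is torsion-free, $\up{\phi^i}M$ is free and $R$ is regular by \cite{AHIY}. For $M=R$, strong $F$-regularity can also be read off from the theory of splitting primes in \cite{AE}.

Over a strongly $F$-regular ring, containments $I_i\subseteq\fm^{\lfloor q/c\rfloor}$ for \emph{some} constant $c$ go back to Aberbach and Leuschke \cite{AL}, and Polstra \cite{Po} obtained versions that are uniform over $\Spec R$. Such containments are the usual way to bound $s(R)$ from below. The new point is the reverse dependence: the constant is itself controlled by the size of the free summand.

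The number $1/s(R)$ is known to bound the order of the local \'etale fundamental group \cite{CST} and the number of torsion divisor classes \cite{Ma}. Upper bounds for $s(R)$ for rings that are not Gorenstein, and for Gorenstein rings of dimension three, are given in \cite{JNSWY}. The bounds on multiplicity of Huneke and Watanabe \cite{HW} involve the embedding dimension.
\end{remark}

\begin{proof}[Proof of Theorem \emph{\ref{thm:main}}]
Let $v$ be a valuation of $R$. By \eqref{eq:splitting}, Proposition \ref{prop:key} applies to each element of $I_{(j+1)i}$ and the ideal $I_{ji}$. As $I_0=\fm$, induction on $j$ gives
\[
v(I_{ji})\ge(\sigma q)^j\,v(\fm)\qquad\text{for all }j\ge0\,.
\]
Choose $v$ with $v(\fm)>0$. Since $\sigma q>1$, the right-hand side tends to infinity, so the ideals $I_{ji}$ intersect in zero. Thus $R$ is strongly $F$-regular.

For $j=1$ and arbitrary $v$ the inequality gives $v(I_i)\ge v(\fm^n)$, whence $I_i\subseteq\ov{\fm^n}$ by \ref{ch:closure}. Now \eqref{eq:colength} and \eqref{eq:sigma} yield
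\[
\mult(R)\binom nd\le\ell(R/\ov{\fm^n})\le\ell(R/I_i)=q^d\,\sigma(\up{\phi^i}R)\le q^d\,.\qedhere
\]
\end{proof}

\begin{corollary}
In the notation of the theorem, $\sigma q\ge2d$ implies $\mult(R)\le d!\,(2/\sigma)^d$.
\end{corollary}

\begin{proof}
One has $d!\binom nd\ge(n-d+1)^d\ge(\sigma q-d)^d\ge(\sigma q/2)^d$.
\end{proof}

The next corollary contains Theorem \ref{ithm:p}. Its last inequality concerns the curvature $\curv_Rk$, the exponential growth rate of the Betti numbers of $k$. By \cite{AHIY}, this is also the growth rate of the Betti numbers of $\up{\phi^i}M$ for every finite $M\ne0$ and $i\ge1$.

\begin{corollary}
\label{cor:mult}
If $s=s(R)$ is positive, then
\[
\mult(R)\le d!\,s^{1-d}\,,\qquad \edim R\le d!\,s^{1-d}+d-1\,,\qquad \curv_Rk\le d!\,s^{1-d}-1\,.
\]
For fixed $d$ and $\varepsilon>0$, the rings of dimension $d$ with $s(R)\ge\varepsilon$, of all positive characteristics, have only finitely many Hilbert functions.
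\end{corollary}

\begin{proof}
By \ref{ch:regular}, $R$ is a Cohen--Macaulay domain. Set $\sigma_i=\sigma(\up{\phi^i}R)$. These numbers converge to $s$, so for $i\gg0$ the theorem applies with $M=R$ and gives
\[
\mult(R)\binom{\lfloor\sigma_iq\rfloor}{d}\le\sigma_iq^d\,.
\]
Dividing by $q^d$ and passing to the limit, we get $\mult(R)s^d/d!\le s$.

For the other two inequalities we may assume that $k$ is infinite. Let $J$ be a minimal reduction of $\fm$. The artinian ring $R/J$ has length $\mult(R)$ and embedding dimension $\edim R-d$, so $\edim R-d\le\mult(R)-1$. Over $R/J$, each Betti number of $k$ is at most $\mult(R)-1$ times the preceding one. The Poincar\'e series of $k$ over $R$ is $(1+t)^d$ times the one over $R/J$, so $\curv_Rk\le\mult(R)-1$.

The final assertion follows from a theorem of Srinivas and Trivedi \cite{ST}: Cohen--Macaulay local rings of given dimension and multiplicity have only finitely many Hilbert functions.
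\end{proof}

So far Proposition \ref{prop:key} has been applied to splitting ideals. Applying it to radical ideals gives the following result.

\begin{corollary}
\label{cor:symbolic}
Assume that $s=s(R)$ is positive. Let $I$ be a non-zero proper radical ideal whose minimal primes have height at most $h$. For positive integers $m,n$ the following hold.
\begin{enumerate}[\quad\rm(1)]
\item If $ms\ge hn$, then $I^{(m)}\subseteq\ov{I^n}$.
\item If $ms\ge h(n+d-1)$, then $I^{(m)}\subseteq I^n$.
\end{enumerate}
In particular, $I^{(cn)}\subseteq I^n$ holds for all $n\ge1$ with $c=\lceil hd/s\rceil$.
\end{corollary}

\begin{remark}
For regular rings the sharper containment $I^{(hn)}\subseteq I^n$ is due to Hochster and Huneke \cite{HH3}, and the first step of the proof below is modeled on their argument. Polstra \cite{Po} proved that each strongly $F$-regular ring admits some constant $c$ as above. The corollary expresses $c$ in terms of $s$, and this is what allows the passage to characteristic zero.
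\end{remark}

\begin{proof}[Proof of Corollary \emph{\ref{cor:symbolic}}]
Let $P$ be a minimal prime of $I$. In the ring $R_P(t)$ the maximal ideal has a reduction $J$ with at most $h$ generators, and $J^{hq}\subseteq J^{[q]}$. By \ref{ch:closure} there is thus an integer $b$, which can be chosen to serve for all $P$, with
\[
P^{hq+b}R_P\subseteq P^{[q]}R_P\qquad\text{for all }q\,.
\]
Fix $f\in I^{(m)}$ and set $j=\lceil(hq+b)/m\rceil$, so that $f^j\in P^{[q]}R_P$. For $\psi$ in $\Hom_R(\up{\phi^i}R,R)$, localization gives $\psi(f^j)\in PR_P\cap R=P$. This holds for each $P$, so $\psi(f^j)$ is in $I$. From Proposition \ref{prop:key} we obtain
\[
j\,v(f)\ge q\,\sigma(\up{\phi^i}R)\,v(I)
\]
for every valuation $v$ of $R$. Dividing by $q$ and passing to the limit gives $h\,v(f)\ge ms\,v(I)$, which proves (1). Part (2) follows from (1) and \eqref{eq:bs}. For the last assertion note that $n+d-1\le nd$.
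\end{proof}

\begin{examples}
\label{ex:sharp}
(1) Let $R$ be the $r$th Veronese subring of $Q=k[\![x_1,\dots,x_d]\!]$, with $k$ algebraically closed, $d\ge2$, and $r$ prime to $p$. One has $s(R)=1/r$; see \cite{WY}. Since
\[
\mult(R)=r^{d-1}\qquad\text{and}\qquad\edim R=\binom{r+d-1}{d-1}\,,
\]
the exponent in Theorem \ref{ithm:p} is optimal in both inequalities.

The prime ideal $P=x_1Q\cap R$ has height one. The element $x_1^{rn}$ lies in $P^{(rn)}$ but not in $\ov{\fm^{n+1}}$, and hence not in $\ov{P^{n+1}}$. Thus the factor $s$ in Corollary \ref{cor:symbolic}(1) cannot be increased.

(2) The local ring at the node of an irreducible nodal curve over an algebraically closed field has $\sigma(\up{\phi^i}R)=1/q$ and is not normal. The hypothesis $\sigma>1/q$ in Theorem \ref{thm:main} is therefore sharp.
\end{examples}

\section{Graded rings}
\label{S:graded}

In this section $k$ is an algebraically closed field of characteristic $p>0$, and $S=\bigoplus_{j\ge0}S_j$ is a finitely generated graded $k$-algebra of dimension $d\ge1$ with $S_0=k$. Let $\fm$ be its homogeneous maximal ideal, and set $R=S_\fm$ and $s(S)=s(R)$. The \emph{$a$-invariant} $a(S)$ is the largest degree in which $\HH^d_\fm(S)$ is not zero.

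\begin{proposition}
\label{prop:graded}
If $s=s(S)$ is positive, then $a=a(S)$ is negative, and the forms of degrees $1,\dots,\lfloor|a|/s\rfloor$ generate an $\fm$-primary ideal.
\end{proposition}

\begin{proof}
Let $f$ be a form of degree $j$ that is not in $I_i$. The map $R\to\up{\phi^i}R$ given by $b\mapsto b^qf$ splits, so it induces an injective map of $\HH^d_\fm(S)$ to itself. The latter sends degree $a$ to degree $qa+j$, whence
\begin{equation}
\label{eq:degree}
j\le-(q-1)a\,.
\end{equation}
As $R$ is strongly $F$-regular, each non-zero form of positive degree lies outside some $I_i$. This gives $a<0$.

Set $t=\lfloor|a|/s\rfloor$, and suppose that all forms of degrees $1,\dots,t$ vanish at a closed point $\xi\ne\fm$ of $\Spec S$. Sending each form $f$ to $f(\xi)u^{\deg f}$ defines a local homomorphism $\rho\colon R\to k[u]_{(u)}$ with $\rho(\fm)\subseteq(u^{t+1})$. For $i\gg0$, Theorem \ref{thm:main} yields
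\[
\rho(I_i)\subseteq(u^{n(t+1)})\qquad\text{with }n=\lfloor q\,\sigma(\up{\phi^i}R)\rfloor\,.
\]
Choose a form $g$ of degree $c>0$ with $g(\xi)\ne0$, and let $f$ be the lowest power of $g$ whose degree exceeds $(q-1)|a|$. By \eqref{eq:degree} it lies in $I_i$, so
\[
n(t+1)\le\deg f\le(q-1)|a|+c\,.
\]
In the limit this reads $s(t+1)\le|a|$, contradicting the choice of $t$.
\end{proof}

\begin{theorem}
\label{thm:family}
Given $d$, $b$, and $\varepsilon>0$, there exist an affine scheme $T$ of finite type over $\BZ$ and a finitely generated graded $\mathcal O_T$-algebra $\mathcal S$ with the following property: every $S$ as above, of any positive characteristic, with $\dim S=d$, $s(S)\ge\varepsilon$, and $|a(S)|\le b$ is isomorphic to the fiber of $\mathcal S$ at a $k$-point of $T$.
\end{theorem}

\begin{proof}
Let $N$ be the factorial of $\lfloor b/\varepsilon\rfloor$. By Proposition \ref{prop:graded} the forms of degree $N$ generate an $\fm$-primary ideal, so $S$ has a system of parameters $x_1,\dots,x_d$ in degree $N$. Being Cohen--Macaulay, $S$ is a graded free module over $A=k[x_1,\dots,x_d]$. The elements of a homogeneous basis have degree at most $a(S)+dN$, which is less than $dN$.

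The algebra $S/(x_1,\dots,x_d)$ vanishes in degrees $\ge dN$, and the number of its generators is bounded in terms of $d$ and $\varepsilon$ by Corollary \ref{cor:mult}. The rank of $S$ over $A$ is therefore bounded, and there are finitely many possibilities for the list of degrees of a basis.

Fix such a list. A structure of graded $A$-algebra on the corresponding free module, with the basis element of degree $0$ as unit, is given by a multiplication table whose entries are forms of prescribed degrees in $A$. Commutativity, associativity, and the unit axiom are equations over $\BZ$ in the finitely many coefficients of these forms. Take for $T$ the disjoint union of the affine schemes so defined, and for $\mathcal S$ the tautological algebra.
\end{proof}

\begin{corollary}
Fix $d\ge2$ and $\varepsilon>0$. Consider the pairs $(Y,L)$, where $Y$ is a normal projective variety of dimension $d-1$ over an algebraically closed field of positive characteristic, and either $L$ is an ample Cartier divisor, or $L=-K_Y$ is $\BQ$-Cartier and ample. The pairs for which
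\[
S=\bigoplus_{j\ge0}\HH^0(Y,\mathcal O_Y(jL))
\]
has $s(S)\ge\varepsilon$ form a bounded family: the rings $S$, and hence the varieties $Y$, are geometric fibers of one family of finite type over $\BZ$.
\end{corollary}

\begin{remark}
For $L=-K_Y$ this is a counterpart in positive characteristic of Jiang's theorem \cite{Ji} that K-semistable complex $\BQ$-Fano varieties of fixed dimension, with volume bounded below, are bounded.
\end{remark}

\begin{proof}
It suffices to bound $a=a(S)$. There are isomorphisms
\[
\HH^{l+1}_\fm(S)_j\cong\HH^{l}(Y,\mathcal O_Y(jL))\qquad\text{for }l\ge1\,.
\]
When $L=-K_Y$, Serre duality gives $a=-1$. When $L$ is Cartier, $\chi(\mathcal O_Y(jL))$ is a polynomial in $j$ of degree $d-1$. Since $S$ is Cohen--Macaulay, this polynomial vanishes for $a<j<0$, and so $|a|\le d$.
\end{proof}

\section{Passage to characteristic zero}
\label{S:zero}

To deduce Theorem \ref{ithm:zero} we need a lower bound for the $F$-signatures of the reductions of a klt singularity. Splitting ideals cannot be lifted to characteristic zero, as their colengths are unbounded. The first step is to replace them with ideals of bounded colength.

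\begin{chunk}
\label{ch:setup}
Let $k$ be an algebraically closed field and $A$ a normal domain, finite over a polynomial subring $k[x]=k[x_1,\dots,x_d]$. Assume that the field of fractions of $A$ is $K=k(x,y)$ for some $y\in A$, and that $g\in k[x,Y]$ satisfies
\[
g(x,y)=0\qquad\text{and}\qquad\delta=\frac{\partial g}{\partial Y}(x,y)\ne0\,.
\]
Let $R$ be the localization of $A$ at a maximal ideal. Set $C=1+2d^2\mult(R/\delta R)$, where the multiplicity is read as $0$ if $\delta$ is a unit.

The extension $k(x)\subseteq K$ is separable, so there is a unique homomorphism of $k$-algebras $\tau\colon K\to K[\![T_1,\dots,T_d]\!]$ with $\tau(x_j)=x_j+T_j$ and $\tau(f)\equiv f\pmod{(T)}$. Write
\[
\tau(f)=\sum_\alpha\partial_\alpha(f)\,T^\alpha\,.
\]
\end{chunk}

The next lemma is a standard application of Hensel's lemma.

\begin{lemma}
\label{lem:taylor}
For every multi-index $\alpha$ one has $\delta^{2|\alpha|}\partial_\alpha(R)\subseteq R$.
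\end{lemma}

\begin{proof}
Let $\tau'$ be the composition of $\tau$ with the substitution $T_j\mapsto\delta^2T_j$. We have to show $\tau'(R)\subseteq R[\![T]\!]$. Expanding $g$ gives
\[
g(x+\delta^2T,\,y+\delta Z)=\delta^2\Big(Z+Z^2h_0+\sum_jT_jh_j\Big)\qquad\text{with }h_0,\dots,h_d\in R[T,Z]\,.
\]
By Hensel's lemma this expression has a root $Z$ in $(T)R[\![T]\!]$. The uniqueness of lifts of simple roots in $K[\![T]\!]$ gives $\tau'(y)=y+\delta Z$, so $\tau'$ maps $k[x,y]$ into $R[\![T]\!]$.

The ring $A$ is integral over $k[x,y]$ and has the same field of fractions, and $R[\![T]\!]$ is normal. Hence $\tau'(A)\subseteq R[\![T]\!]$. Elements of $A$ outside the maximal ideal are sent to units, so the inclusion extends to $R$.
\end{proof}

The proof below uses the stability of splitting ideals under differential operators, an idea that goes back to Smith \cite{Sm}; see also \cite{BJN}.

\begin{proposition}
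\label{prop:approx}
In the setting of \emph{\ref{ch:setup}}, assume that $k$ has characteristic $p>0$ and that $R$ is strongly $F$-regular.

For each integer $N\ge1$ there is an ideal $\fb$ with $\fm^N\subseteq\fb\subseteq\fm$,
\[
\fpt(\fb)\le\frac dN\,,\qquad\text{and}\qquad\mult(\fb)\le d!\,s(R)\,N^d+CN^{d-1}\,.
\]
\end{proposition}

\begin{proof}
By \eqref{eq:tucker} and \eqref{eq:hk} we can fix $q=p^i$ with
\begin{equation}
\label{eq:choice}
\mult(I_i)\le q^d\big(d!\,s(R)+1/N\big)\,.
\end{equation}
Set $\fb=\{b\in R\mid b^q\in I_i^N\}$. From $\fm^{[q]}\subseteq I_i\subseteq\fm$ we get $\fm^N\subseteq\fb\subseteq\fm$.

Let $J$ be a reduction of $I_i$ generated by $d$ elements. By \eqref{eq:splitting} there are inclusions $J^{dp^j}\subseteq J^{[p^j]}\subseteq I_{i+j}$, so $\fpt(J)\le d/q$. On the other hand, $\fb^q\subseteq\ov{\fb^{[q]}}\subseteq\ov{J^N}$. Thus \eqref{eq:fpt} gives $N\fpt(\fb)\le q\fpt(J)\le d$.

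To estimate the multiplicity, we first prove
\begin{equation}
\label{eq:descent}
\delta^{2dq}I_i^N\subseteq\fb^{[q]}\,.
\end{equation}
Let $\alpha$ and $\beta$ range over $\{0,\dots,q-1\}^d$. For $h\in K$ one has $\tau(h^q)\equiv h^q$ modulo $(T_1^q,\dots,T_d^q)$, so $\partial_\alpha$ is $K^q$-linear. By Lemma \ref{lem:taylor}, the operator $D_\alpha=\delta^{2|\alpha|}\partial_\alpha$ is then an $R$-linear endomorphism of $\up{\phi^i}R$, and as such it preserves $I_i$. The Leibniz rule
\[
D_\alpha(ff')=\sum_{\beta\le\alpha}D_\beta(f)\,D_{\alpha-\beta}(f')
\]
shows that it preserves $I_i^N$ as well.

The monomials $x^\beta$ form a basis of $K$ over $K^q$. Given $f\in I_i^N$, write $f=\sum_\beta h_\beta^qx^\beta$ with $h_\beta\in K$. Applying $\tau$ and reducing modulo $(T_1^q,\dots,T_d^q)$, we get an equality of polynomials
\[
\sum_\alpha\partial_\alpha(f)\,T^\alpha=\sum_\beta h_\beta^q\,(x+T)^\beta\,.
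\]
Substituting $T-x$ for $T$ exhibits each $h_\beta^q$ as a $k[x]$-linear combination of the elements $\partial_\alpha(f)$. As $|\alpha|\le dq$, it follows that $(\delta^{2d}h_\beta)^q$ lies in $I_i^N$. Since $R$ is normal, $\delta^{2d}h_\beta$ lies in $R$, and hence in $\fb$. Therefore $\delta^{2dq}f=\sum_\beta(\delta^{2d}h_\beta)^qx^\beta$ is in $\fb^{[q]}$, which proves \eqref{eq:descent}.

Set $\fn=(\fm^N)^{[q]}$. By \eqref{eq:descent}, for each $m\ge1$ the ideal $(\fb^{[q]})^m$ contains $\delta^{2dqm}I_i^{Nm}+\fn^m$. Filtering by the powers of $\delta$ gives
\[
\ell\big(R/(\fb^{[q]})^m\big)\le\ell\big(R/I_i^{Nm}\big)+2dqm\cdot\ell\big(R/(\delta R+\fn^m)\big)\,.
\]
The ideals $\fb^{[q]}$ and $\fn$ are reductions of $\fb^q$ and $\fm^{Nq}$, respectively. Multiplying by $d!/m^d$ and letting $m$ grow, we obtain
\[
q^d\mult(\fb)\le N^d\mult(I_i)+2d^2q\,(Nq)^{d-1}\mult(R/\delta R)\,.
\]
It remains to divide by $q^d$ and invoke \eqref{eq:choice}.
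\end{proof}

From now on $(X,\Delta)$ is a klt pair of dimension $d\ge1$ over $\BC$, with $\Delta$ an effective $\BQ$-divisor, and $(R,\fm)$ is the local ring of $X$ at a closed point $x$.

\begin{chunk}
\label{ch:volume}
The normalized volume was defined by Li \cite{Li} in terms of valuations, and he proved that it is positive. We use the following description, due to Liu \cite{Liu}; see \cite{LLX} for pairs:
\[
\nvol(x,X,\Delta)=\inf\big\{\lct(X,\Delta;\fb)^d\,\mult(\fb)\ \big|\ \fb\text{ is $\fm$-primary}\big\}\,.
\]
Here $\lct$ denotes the log canonical threshold. Set $\theta=\nvol(x,X,\Delta)/d^d$.
\end{chunk}

\begin{chunk}
\label{ch:reduction}
We may assume $X=\Spec A$. Noether normalization and the primitive element theorem provide data as in \ref{ch:setup}. Choose a finitely generated subring $B\subset\BC$ over which these data, the divisor $\Delta$, and the point $x$ are defined. Each homomorphism $\mu\colon B\to\ov\BF_p$, for any prime $p$, yields by base change a \emph{reduction} of the data; its local ring at the given point is denoted by $R_\mu$.

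A property holds for \emph{general} $\mu$ if there is a non-zero $b\in B$ such that it holds whenever $\mu(b)\ne0$. Enlarging $B$ does not affect this notion. A set of homomorphisms is \emph{dense} if no non-zero element of $B$ is killed by all of them. Two standard facts are needed.
\begin{enumerate}[\quad\rm(a)]
\item For general $\mu$ the reduction is again as in \ref{ch:setup}, with the same $d$ and $C$. For any fixed $\fm$-primary ideal $\fb$, the ideals $\fb$ and $\fb_\mu$ have the same Hilbert function for general $\mu$. This follows from generic freeness, applied to associated graded rings, and from the constructibility theorems in \cite[\S9]{EGA}.
\item For general $\mu$ the ring $R_\mu$ is strongly $F$-regular. If $\fb$ is $\fm$-primary and $t<\lct(X,\Delta;\fb)$ is a positive rational number, then $\fpt(\fb_\mu)\ge t$ for general $\mu$.
\end{enumerate}
For $\Delta=0$, fact (b) is due to Hara and Yoshida \cite{HY}. For any $\Delta$ it follows from Takagi's theorem \cite{Ta} that general reductions of a klt pair are strongly $F$-regular. One applies it to the boundary $\Delta+(t/m)\operatorname{div}(f)$, where $f$ is a product of $m>t$ general elements of $\fb$.
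\end{chunk}

\begin{proposition}
\label{prop:transfer}
For each real number $\sigma$ with $0<\sigma<\theta/d!$, one has $s(R_\mu)>\sigma$ for general $\mu$.
\end{proposition}

\begin{remark}
Whether $s(R_\mu)$ stays away from zero was asked in \cite{CST}. Cases of this question are settled by Takagi and Yamaguchi \cite{TY} and by Liu and Pande \cite{LP}. The use of Hilbert schemes in the proof below is similar to that in \cite{BL}.
\end{remark}

\begin{proof}[Proof of Proposition \emph{\ref{prop:transfer}}]
Choose $N$ with $d!\,\sigma+C/N<\theta$. After inverting an element of $B$ we may assume that, for every $\mu$, the reduction is as in \ref{ch:setup} with the same $C$ and the ring $R_\mu$ is strongly $F$-regular. We may also assume that the model $E$ of $R/\fm^N$ is a finite free $B$-module.

If the assertion fails, then the set $Z$ of those $\mu$ with $s(R_\mu)\le\sigma$ is dense. For each $\mu\in Z$, Proposition \ref{prop:approx} provides a proper ideal $\fb(\mu)$ of $R_\mu$, containing the $N$th power of the maximal ideal, with
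\begin{equation}
\label{eq:bounds}
\fpt(\fb(\mu))\le d/N\qquad\text{and}\qquad\mult(\fb(\mu))\le(d!\,\sigma+C/N)N^d\,.
\end{equation}

The ideals of $E$ with locally free quotient are parametrized by a closed subscheme $H$ of a finite disjoint union of Grassmannians over $B$. Each $\fb(\mu)$ defines a point of $H$ lying over $\mu$. As $Z$ is dense, some irreducible component of the closure of these points dominates $\Spec B$. Let $\Spec B'$ be a non-empty affine open subset of that component, with its reduced structure. The ring $B'$ is a finitely generated domain containing $B$, so it embeds in $\BC$ over $B$.

The universal ideal now yields an ideal $\fb$ of $R$ with $\fm^N\subseteq\fb\subseteq\fm$, defined over $B'$. By construction, its reductions along a dense set of homomorphisms from $B'$ are among the ideals $\fb(\mu)$. From \eqref{eq:bounds} and \ref{ch:reduction} we conclude that
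\[
\lct(X,\Delta;\fb)\le d/N\qquad\text{and}\qquad\mult(\fb)\le(d!\,\sigma+C/N)N^d\,.
\]
Consequently $\lct(X,\Delta;\fb)^d\mult(\fb)<d^d\theta$, which contradicts \ref{ch:volume}.
\end{proof}

\begin{proof}[Proof of Theorem \emph{\ref{ithm:zero}}]
Fix $\sigma$ with $0<\sigma<\theta/d!$. For general $\mu$ the rings $R$ and $R_\mu$ have the same Hilbert function, and $s(R_\mu)>\sigma$ by Proposition \ref{prop:transfer}. Corollary \ref{cor:mult} gives
\[
\mult(R)\le d!\,\sigma^{1-d}\qquad\text{and}\qquad\edim R\le d!\,\sigma^{1-d}+d-1\,.
\]
Letting $\sigma$ tend to $\theta/d!$ proves the two inequalities.

Now assume $m\theta>d!\,h(n+d-1)$, and choose $\sigma<\theta/d!$ with $m\sigma\ge h(n+d-1)$. Suppose that some $f\in I^{(m)}$ is not in $I^n$. We may take $f$ in $A$, and we write $I$ and $\fm$ also for the contractions of these ideals to $A$. There is an element $u\in A$, regular on $A/I$, with $uf\in I^m$. By Krull's intersection theorem there is an integer $l$ with $f\notin I^n+\fm^l$.

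Enlarge $B$ so that $I$, $f$, and $u$ are defined over it. By generic freeness and \cite[\S9]{EGA}, for general $\mu$ the ideal $I_\mu$ is non-zero and radical with minimal primes of height at most $h$, the element $u_\mu$ is regular modulo $I_\mu$, and
\[
u_\mu f_\mu\in I_\mu^m\,,\qquad f_\mu\notin I_\mu^n+\fm_\mu^l\,.
\]
Thus in $R_\mu$ the element $f_\mu$ lies in $I_\mu^{(m)}$ but not in $I_\mu^n$. As $s(R_\mu)>\sigma$ for general $\mu$, this contradicts Corollary \ref{cor:symbolic}(2).
\end{proof}

\begin{remark}
The cone over the $r$th Veronese embedding of $\mathbb P^{d-1}$, with $d\ge2$, has $\theta=1/r$ at its vertex; see \cite{LLX}. As in Example \ref{ex:sharp}(1), this shows that the exponent in Theorem \ref{ithm:zero} is optimal.
\end{remark}

\end{document}
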